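\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bits}{\{0,1\}}
\newcommand{\g}[1]{\mathsf{#1}}
\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\upd}[2]{\langle #1{\leftarrow}#2\rangle}
\newcommand{\bit}{\operatorname{bit}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\prev}{\operatorname{prev}}

\title{Pushdown Reachability Requires $N^{2}$ Time\\ on Random Access Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pushdown reachability asks whether a given pushdown automaton (PDA) has an accepting run. Balasubramanian and Majumdar recently showed that multitape Turing machines cannot solve it in time $O(N^{2-\epsilon})$, and cannot decide intersection non-emptiness of one PDA and $k-1$ NFAs in time $O(N^{2k-\epsilon})$. We prove these lower bounds, in a sharper form, for the word RAM. For every fixed $k\ge1$, a deterministic word RAM needs $N^{2k}/2^{O(\sqrt{\log N})}$ steps at every sufficiently large size $N$, even if all the automata are sparse and deterministic and have binary alphabets. The case $k=1$ is the first unconditional super-linear lower bound for pushdown reachability on random access machines.

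As a consequence, two-way nondeterministic pushdown automata accept strictly more languages than two-way deterministic ones. More generally, a nondeterministic one with $k$ heads cannot always be replaced by a deterministic one with $2k-1$ heads.
\end{abstract}

\section{Introduction}\label{sec:intro}

The running time of an algorithm is normally measured on a random access machine (RAM). In this model, few natural problems in $\mathsf P$ are known unconditionally to need more than near-linear time. This paper shows that pushdown reachability is one of them: a deterministic word RAM needs $N^{2-o(1)}$ steps on instances of size $N$.

The input to the problem is a pushdown automaton (PDA), and the question is whether some run leads from its initial state to its final state. The problem is the algorithmic core of interprocedural dataflow analysis~\cite{RHS95} and of model checking for recursive programs~\cite{BEM97}. It can be solved in cubic time on a RAM, and the known improvements save polylogarithmic factors~\cite{Chaudhuri08,Majumdar26}. A standard generalization adds $k-1$ nondeterministic finite automata (NFAs) and asks for a word accepted by all $k$ machines. This problem can be solved in time $O(N^{3k})$~\cite{BCM25}.

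\paragraph*{Lower bounds.}
Polynomial lower bounds inside $\mathsf P$ are known for some families of problems with a parameter. Adachi, Iwata and Kasai~\cite{AIK84} proved them for pebble games. Swernofsky and Wehar~\cite{SW15} proved an $N^{\Omega(k)}$ bound for the intersection problem above. A recent preprint~\cite{OpenAI26} proves an $n^{\Omega(k)}$ bound for $k$-dimensional Weisfeiler--Leman equivalence, which holds on RAMs and at all large input sizes. Bounds of this form survive a change of machine model, but are informative only for large values of the parameter.

The closest work to ours is by Balasubramanian and Majumdar~\cite{BM26}. For all $k\ge1$ and $\epsilon>0$, they rule out time $O(N^{2k-\epsilon})$ for the intersection problem on deterministic multitape Turing machines. Their proof depends on the locality of tapes. The general simulation of a RAM by a multitape machine has quadratic overhead~\cite{CR73}, so for RAMs their theorem yields only the exponent $k$. In particular, it leaves open whether a RAM can solve pushdown reachability in linear time.

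\paragraph*{Our results.}
We obtain the full exponent on the word RAM. Words may have polylogarithmic length, and the instruction set may contain any polynomial-time operations on words.

\begin{theorem}[Lower Bound for Pushdown Reachability]\label{thm:reach}
Every deterministic word RAM that decides pushdown reachability takes at least $N^2/2^{O(\sqrt{\log N})}$ steps on some sparse instance of size $N$, for all sufficiently large $N$.
\end{theorem}

\begin{theorem}[Lower Bound for Intersection Non-Emptiness]\label{thm:inter}
Fix $k\ge1$. Every deterministic word RAM that decides intersection non-emptiness of one PDA and $k-1$ NFAs takes at least $N^{2k}/2^{O(\sqrt{\log N})}$ steps on some instance of size $N$, for all sufficiently large $N$.
\end{theorem}

A word RAM simulates a multitape Turing machine with constant overhead, so Theorem~\ref{thm:inter} implies the main theorem of~\cite{BM26}. It doubles the exponent known for RAMs. It also replaces the loss $N^{\epsilon}$ by $2^{O(\sqrt{\log N})}$, and it holds at every large size instead of infinitely many. Raising the exponent beyond $2k$ would imply a super-linear lower bound for SAT (Remark~\ref{rem:sat}).

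The change of model has a consequence in automata theory. Write $\mathrm{2NPDA}(k)$ and $\mathrm{2DPDA}(k)$ for the classes of languages accepted by two-way nondeterministic and deterministic pushdown automata with $k$ input heads.

\begin{theorem}[Separation for Two-Way Pushdown Automata]\label{thm:twoway}
For every $k\ge1$, we have $\mathrm{2NPDA}(k)\not\subseteq\mathrm{2DPDA}(2k-1)$. In particular, $\mathrm{2DPDA}(1)\subsetneq\mathrm{2NPDA}(1)$.
\end{theorem}

Two-way pushdown automata have been studied since the 1960s~\cite{GHI67,Galil77}. Chrobak~\cite{Chrobak84} separated determinism from nondeterminism when the stack is a counter, but to our knowledge the question was open for a general stack. The proof combines our lower bound with Cook's linear-time RAM simulation of deterministic two-way pushdown automata~\cite{Cook71}. The multitape bound does not suffice here, because the classical simulation of these automata on tapes takes time $O(n^2\log n)$~\cite{AHU68}.

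\paragraph*{Proof Idea: From RAMs to small PDAs.}
Balasubramanian and Majumdar introduce \emph{relation programs}, which are systems of monotone equations between sets of $H$-bit strings. They compile such a program into a PDA of size about $2^{H/2}$. For a Turing machine running in time $T$, they achieve $H=\log T+O(1)$ by using a highly regular circuit of size $O(T\log T)$. Circuits of near-linear size are not known for RAMs.

However, the equations of a relation program may be circular, and cycles help. Heath, Kolesnikov and Ostrovsky~\cite{HKO23} and Heath~\cite{Heath23} showed that circuits with cycles simulate RAMs with polylogarithmic overhead. We take two ideas from this work. The first is to arrange memory as a tree, so that each stored record is read at most once. The second is to serve the reads by a radix-sorting network in which no request waits for a later one.

A bound on the size of such a circuit is not enough for us. The reduction has only about $\sqrt T$ time, so it cannot write the circuit down. Ordinary uniformity does not help either, since a constant factor in $H$ divides the final exponent by that factor. Our main technical contribution is a simulation of RAMs with $H=\log T+O(\log\log T)$, in which every dependency is followed by overwriting bits of a single address.

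The proof has three reductions. The first turns a RAM computation into an \emph{array program}, a short list of rules for filling arrays of length $2^H$. A memory request made at time $t$ starts at index $t$ and moves to the index that it wants to read. On the way, its index consists of a prefix of its destination, followed by the number of earlier requests with the same prefix. Each record is read at most once, so this count shrinks as the prefix grows, and the two always fit into $H$ bits together.

The second reduction turns array programs into relation programs. The third is the compilation of~\cite{BM26}, which we prove again in a form that yields deterministic automata over binary alphabets. We finish with a direct diagonalization, which gives a hard instance of every large size.

\paragraph*{Conditional bounds and fine-grained complexity.}
Larger RAM lower bounds for these problems had been derived from the clique hypothesis~\cite{BCM25} and from the NFA acceptance hypothesis~\cite{BGKL24}. Both hypotheses have now been refuted~\cite{WZ26,Jin26}. Our bounds concern deterministic algorithms and use no hypothesis.

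\section{Preliminaries}\label{sec:prelims}

Logarithms are to base $2$. We identify $\bits^H$ with $\{0,\dots,2^H-1\}$. We write $\bit_i(u)$ for bit $i$ of $u$, where bit $0$ is the least significant, and $u\upd ic$ for $u$ with bit $i$ set to $c$.

\begin{definition}[NFAs and PDAs]
An \emph{NFA} consists of finitely many states, an initial state, final states, and transitions that each read one letter. A \emph{PDA} is an NFA in which every transition also carries a stack operation: do nothing, push a given symbol, or pop a given symbol. A PDA accepts a word if some run on that word leads from the initial state with empty stack to a final state with empty stack. The \emph{size} of an automaton is its number of states plus its number of transitions. An automaton is \emph{deterministic} if at most one transition leaves each state on each letter.
\end{definition}

A deterministic automaton with a binary input alphabet is \emph{sparse}: it has at most twice as many transitions as states. For fixed $k\ge1$, the \emph{intersection non-emptiness problem} is the following.
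\begin{quote}
\emph{Given:} A PDA $M_1$ and NFAs $M_2,\dots,M_k$ over a common input alphabet.\\
\emph{Decide:} Do $M_1,\dots,M_k$ accept a common word?
\end{quote}
The size $N$ of an instance is the largest size of its automata. The case $k=1$ is \emph{pushdown reachability}. We fix any self-delimiting encoding of instances that can be produced from the transition lists in time $N\log^{O(1)}N$. By padding, we assume that its length depends only on $N$.

\begin{definition}[Word RAM]
A \emph{word RAM} with word size $w$ has a fixed number of registers and $2^w$ memory cells, each holding $w$ bits. Its \emph{program} is a finite list of instructions, each costing one step. An instruction can load a constant, load or store at the address held in a register, jump if one register is smaller than another, accept, reject, or apply a word operation to two registers. A \emph{word operation} is any operation on $w$-bit words that a Turing machine computes in time $\poly(w)$. The input is stored in the first cells, one bit per cell, and everything else is initially zero. A program is \emph{basic} if its only word operations are addition and subtraction modulo $2^w$.
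\end{definition}

Given enough memory, a basic program simulates a multitape Turing machine with constant overhead. It can therefore perform any fixed word operation in $\poly(w)$ steps. Theorems~\ref{thm:reach} and~\ref{thm:inter} follow from the next statement.

\begin{theorem}[Main Theorem]\label{thm:main}
For every $k\ge1$ there is a constant $c$ with the following property. Let $\mathcal S$ be a word RAM program and let $\kappa\ge2$. Let $N$ be sufficiently large, and let $w\le\log^\kappa N$ be a word size for which instances of size $N$ fit into the memory. Then there is an instance of size $N$ of the intersection non-emptiness problem on which $\mathcal S$, run with word size $w$, does not halt with the correct answer within
\[
N^{2k}\big/\,2^{c\sqrt{\log N}}
\]
steps. The automata of this instance are deterministic, and their input and stack alphabets are binary.
\end{theorem}

In \emph{Dyck-2 reachability}, the edges of a graph are labeled by brackets of two kinds, and one asks for a well-bracketed path between two given vertices. Read a push as an opening bracket, a pop as a closing bracket, and any other transition as a path labeled by a matching pair. The case $k=1$ then gives the following.

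\begin{corollary}
Dyck-2 reachability on graphs with $O(N)$ vertices and edges requires $N^{2-o(1)}$ time on a deterministic word RAM.
\end{corollary}

Sections~\ref{sec:ram}, \ref{sec:rel} and~\ref{sec:aut} give the three reductions. Their running times refer to multitape Turing machines. Section~\ref{sec:fin} proves Theorems~\ref{thm:main} and~\ref{thm:twoway}.

\section{From Random Access Machines to Array Programs}\label{sec:ram}

\subsection{Array Programs}

A \emph{mask} $\mu$ assigns constants to some of the $H$ bit positions. We write $u\langle\mu\rangle$ for the result of overwriting these positions of $u$.

\begin{definition}[Array program]
An \emph{array program} with address length $H$ and width $B$ consists of finitely many array names and finitely many \emph{rules}
\[
X[u]\ \Leftarrow\ C\big(u,\ Y_1[u\langle\mu_1\rangle],\dots,Y_n[u\langle\mu_n\rangle]\big),\qquad 0\le n\le2 .
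\]
Here $X,Y_1,\dots,Y_n$ are arrays and $\mu_1,\dots,\mu_n$ are masks. The Boolean circuit $C$ outputs a $B$-bit value and one further bit, called $\g{ok}$. The \emph{size} of the program is $H+B$ plus the length of its description.

A \emph{fact} has the form $X[u]=v$ with $u\in\bits^H$ and $v\in\bits^B$. The \emph{derivable} facts form the least set that is closed under the rules in the following sense. If the \emph{premises} $Y_m[u\langle\mu_m\rangle]=v_m$ are derivable for $1\le m\le n$, and $C(u,v_1,\dots,v_n)$ outputs $v$ with $\g{ok}=1$, then $X[u]=v$ is derivable. The program is \emph{consistent} if at most one value is derivable for each $X$ and $u$.
\end{definition}

We also allow premises at the index $u-1$, for $u>0$. If $i$ is the position of the lowest $1$ in $u$, then $u-1$ is obtained by setting bit $i$ to $0$ and all lower bits to $1$. So such a rule abbreviates $H$ ordinary rules, one for each $i$, whose circuits check that $i$ is the right position.

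\begin{theorem}\label{thm:array}
Let $M$ be a basic program, $W$ a word size, $x$ an input with $|x|\le2^W$, and $h\ge1$. Put $s=|M|+|x|+W+h$. In time $\poly(s)$ one can compute a consistent array program with address length $H=h+O(\log s)$, an array $X$ and an index $u$, such that some fact $X[u]=v$ is derivable. If $M$ with word size $W$ halts on $x$ within $2^h$ steps, then the first bit of $v$ is $1$ if and only if $M$ accepts $x$.
\end{theorem}

The proof has four parts. We first move the memory to a tree. We then describe the computation by records that are read at most once, find routes for the read requests, and write the routes as rules.

\subsection{Part 1: A Machine on a Tree}

Storing the memory of a RAM on a tree-shaped tape is classical~\cite{PR81}. Take the infinite tree in which every vertex has three edges, colored $0$, $1$ and $2$, and choose a root. Let $v\cdot d$ be the neighbor of $v$ along color $d$, so that $(v\cdot d)\cdot d=v$.

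A \emph{tree machine} has a $b$-bit state and one head, which starts at the root. Every vertex holds $b$ bits, initially all zero. The machine is given by an initial state $q_0$ and a circuit $\Delta$. Suppose that at time $t$ the state is $q_t$, and the head is at a vertex $v_t$ with content $\sigma_t$. The machine computes
\[
(q_{t+1},\sigma'_t,d_t)=\Delta(q_t,\sigma_t),
\]
writes $\sigma'_t$ at $v_t$, and moves to $v_{t+1}=v_t\cdot d_t$.

We simulate $M$ by a tree machine. First prefix $M$ with $O(|x|)$ instructions that store $x$ and clear the registers, so that it can start on an empty memory. To an address $\alpha_1\cdots\alpha_W$, assign the walk from the root with colors $e_1,\dots,e_W$, where $e_0=0$ and $e_i=(e_{i-1}+1+\alpha_i)\bmod3$. This walk never backtracks, and its colors determine the address. So different addresses lead to different vertices, and these vertices serve as the memory cells.

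Each instruction is simulated by a round of $2W$ moves. The head walks to the cell that the instruction addresses, the instruction is executed there, and the head returns along $e_W,\dots,e_1$. An instruction without a memory access walks to address $0$ and leaves that cell unchanged. So do all rounds after $M$ has halted. The state holds the registers, the program counter, the address of the current round and the position within the round. Its first bit records whether $M$ has accepted. The circuit $\Delta$ can be computed in time $\poly(s)$.

Choose a power of two $T=O(W(2^h+|x|))$ that covers the prefix and $2^h$ further rounds. Put $H=\log T+1$, so that $H=h+O(\log s)$. If $M$ halts within $2^h$ steps, then the first bit of $q_T$ is its answer.

\subsection{Part 2: Records That Are Read Once}

For a time $t$ and a color $d$, let $\lambda_t(d)$ be the last time before $t$ at which the head was at $v_t\cdot d$. If there is no such time, let $\lambda_t(d)=\bot$. The \emph{record} of time $t$ is
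\[
z_t=\big(q_{t+1},\ \sigma'_t,\ d_t,\ \lambda_t(0),\lambda_t(1),\lambda_t(2)\big).
\]
The \emph{blank record} $z_\bot$ has $\bot$ in the last three fields and zeros elsewhere.

Let $\prev(t)=\lambda_t(d_t)$. This is the time of the previous visit to the vertex that the head is about to enter. For $0\le t<T$, define the \emph{request} $a_t$ and the \emph{answer} $y_t$ by
\[
(a_t,y_t)=\begin{cases}\big(\prev(t),\ z_{\prev(t)}\big)&\text{if }\prev(t)\ne\bot,\\ (T+t,\ z_\bot)&\text{otherwise.}\end{cases}
\]
Then $a_t<2^H$, and $a_t<T$ implies $a_t<t$. Also $a_t=\operatorname{addr}(t,z_t)$ for a circuit $\operatorname{addr}$ of size $\poly(s)$.

\begin{lemma}\label{lem:records}
The requests $a_0,\dots,a_{T-1}$ are pairwise distinct. Moreover, one can compute in time $\poly(s)$ a circuit $F$ with $z_{t+1}=F(t,z_t,y_t)$ for all $t<T-1$.
\end{lemma}

\begin{proof}
If $\prev(t)=p\ne\bot$, then $t+1$ is the first time after $p$ at which the head is at $v_p$. So $p$ determines $t$. The other requests have the form $T+t$, so they differ from these and from each other.

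The content $\sigma_{t+1}$ was written during the previous visit to $v_{t+1}$, or is zero if there was none. In both cases it is the second field of $y_t$. Since $z_t$ contains $q_{t+1}$, the circuit $\Delta$ gives the first three fields of $z_{t+1}$.

For the other fields, note first that $\lambda_{t+1}(d_t)=t$. Now let $d\ne d_t$. In a tree, every walk from $v_{t+1}\cdot d$ to $v_t$ passes through $v_{t+1}$. So every visit to $v_{t+1}\cdot d$ up to time $t$ is followed by a visit to $v_{t+1}$ before time $t$. If $\prev(t)=\bot$, this shows that $\lambda_{t+1}(d)=\bot$. Otherwise all visits to $v_{t+1}\cdot d$ up to time $t$ precede $\prev(t)$, and $\lambda_{t+1}(d)=\lambda_{\prev(t)}(d)$. In both cases $\lambda_{t+1}(d)$ is the corresponding field of $y_t$.
\end{proof}

\subsection{Part 3: Routing the Requests}

We have to carry a request from index $t$ to index $a_t$, and its answer back, by changing one bit of the index at a time. The route must not depend on later requests, because these may depend on the answer.

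For $0\le j\le H$, say that two times $t,t'<T$ are in the same \emph{$j$-group} if $\lfloor a_t/2^j\rfloor=\lfloor a_{t'}/2^j\rfloor$. Let $\rho_j(t)$ be the number of times before $t$ in the $j$-group of $t$, and put
\[
\pi_j(t)=2^j\lfloor a_t/2^j\rfloor+\rho_j(t).
\]
The requests are distinct, so a $j$-group has at most $2^j$ members and $\rho_j(t)<2^j$. This gives three properties.
\begin{enumerate}[label=(P\arabic*)]
\item $\pi_H(t)=t$ and $\pi_0(t)=a_t$.
\item $\pi_j$ is injective, and $\pi_j(t)$ agrees with $a_t$ in all positions from $j$ upwards.
\item $2^j$ divides $\pi_j(t)$ if and only if $t$ is the first member of its $j$-group. Otherwise $\pi_j(t)-1=\pi_j(t')$, where $t'<t$ is the preceding member.
\end{enumerate}
For example, for $H=3$ and the numbers $(a_0,\dots,a_3)=(5,2,7,3)$, the maps $\pi_3,\pi_2,\pi_1,\pi_0$ are $(0,1,2,3)$, $(4,0,5,1)$, $(4,2,6,3)$ and $(5,2,7,3)$.

To pass from $\pi_j(t)$ to $\pi_{j-1}(t)$, we correct the bits starting from the least significant one. For $1\le j\le H$ and $0\le\ell\le j$, let $\pi_{j,\ell}(t)$ agree with $\pi_{j-1}(t)$ in the positions below $\ell$, and with $\pi_j(t)$ in all other positions. Then $\pi_{j,0}=\pi_j$, and $\pi_{j,j}=\pi_{j-1}$ by (P2). Put $c_j(t)=\bit_{j-1}(a_t)$. The next lemma is the usual packing argument for butterfly networks~\cite{Leighton92}.

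\begin{lemma}\label{lem:route}
If $t'\ne t$ and $c_j(t')=c_j(t)$, then $\pi_{j,\ell}(t')\ne\pi_{j,\ell}(t)$.
\end{lemma}

\begin{proof}
Suppose that $t'<t$ and $\pi_{j,\ell}(t')=\pi_{j,\ell}(t)$. The positions from $j$ upwards show that $t'$ and $t$ are in the same $j$-group. Since $c_j(t')=c_j(t)$, they are also in the same $(j-1)$-group, which is a subset of that $j$-group. Counting the members of both groups in the interval $[t',t)$ gives
\[
0<\pi_{j-1}(t)-\pi_{j-1}(t')\le\pi_j(t)-\pi_j(t').
\]
The right-hand side is less than $2^\ell$, because $\pi_j(t)$ and $\pi_j(t')$ agree from position $\ell$ upwards. So $\pi_{j-1}(t)$ and $\pi_{j-1}(t')$ differ modulo $2^\ell$. But they agree in the positions below $\ell$, a contradiction.
\end{proof}

\subsection{Part 4: The Rules}

For $1\le j\le H$, let $n_j(t)$ be the pair $(n_0,n_1)$, where $n_c$ counts the times $t'\le t$ in the $j$-group of $t$ with $c_j(t')=c$. For $c=c_j(t)$ we have $\rho_{j-1}(t)=n_c-1$, and so
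\begin{equation}\label{eq:dest}
\pi_{j-1}(t)=2^{j-1}\lfloor a_t/2^{j-1}\rfloor+n_c-1 .
\end{equation}

The \emph{intended facts of time $t$}, for $0\le t<T$, are the following:
\begin{align*}
\g{Rec}[t]&=z_t, & \g{Cnt}_j[\pi_j(t)]&=n_j(t),\\
\g{Req}_j[\pi_j(t)]&=a_t, & \g{Fwd}^{c}_{j,\ell}[\pi_{j,\ell}(t)]&=(a_t,\pi_{j-1}(t)),\\
\g{Ans}_j[\pi_j(t)]&=y_t, & \g{Back}^{c}_{j,\ell}[\pi_{j,\ell}(t)]&=y_t .
\end{align*}
On the left, $0\le j\le H$. On the right, $1\le j\le H$, $0\le\ell\le j$ and $c=c_j(t)$. All values are padded to a common width $B=\poly(s)$. By (P2) and Lemma~\ref{lem:route}, each entry of each array occurs in at most one intended fact, and this fact belongs to a unique time.

The program has the rules below, for all $1\le j\le H$, $0\le\ell<j$ and $c,e\in\bits$. The side conditions are checked by the bit $\g{ok}$. We write $\chi(0)=(1,0)$ and $\chi(1)=(0,1)$.

\begin{center}\small
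\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}llll@{}}
\toprule
&Premises&Condition&Conclusion\\
\midrule
R1&none&$u=0$&$\g{Rec}[u]=z_0$\\
R2&$\g{Rec}[u-1]=z$, $\g{Ans}_H[u-1]=y$&$0<u<T$&$\g{Rec}[u]=F(u-1,z,y)$\\
R3&$\g{Rec}[u]=z$&&$\g{Req}_H[u]=\operatorname{addr}(u,z)$\\
\midrule
R4&$\g{Req}_j[u]=a$&$2^j\mid u$&$\g{Cnt}_j[u]=\chi(\bit_{j-1}(a))$\\
R5&$\g{Req}_j[u]=a$, $\g{Cnt}_j[u-1]=n$&$2^j\nmid u$&$\g{Cnt}_j[u]=n+\chi(\bit_{j-1}(a))$\\
R6&$\g{Req}_j[u]=a$, $\g{Cnt}_j[u]=(n_0,n_1)$&$\bit_{j-1}(a)=c$&$\g{Fwd}^c_{j,0}[u]=(a,p^*)$\\
R7&$\g{Fwd}^c_{j,\ell}[u\upd\ell e]=(a,p)$&$\bit_\ell(p)=\bit_\ell(u)$&$\g{Fwd}^c_{j,\ell+1}[u]=(a,p)$\\
R8&$\g{Fwd}^c_{j,j}[u]=(a,p)$&&$\g{Req}_{j-1}[u]=a$\\
\midrule
R9&$\g{Req}_0[u]=a$, $\g{Rec}[u]=z$&&$\g{Ans}_0[u]=z$\\
R10&$\g{Req}_0[u]=a$&$u\ge T$&$\g{Ans}_0[u]=z_\bot$\\
\midrule
R11&$\g{Fwd}^c_{j,j}[u]=(a,p)$, $\g{Ans}_{j-1}[u]=y$&&$\g{Back}^c_{j,j}[u]=y$\\
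R12&$\g{Fwd}^c_{j,\ell}[u]=(a,p)$, $\g{Back}^c_{j,\ell+1}[u\upd\ell e]=y$&$\bit_\ell(p)=e$&$\g{Back}^c_{j,\ell}[u]=y$\\
R13&$\g{Back}^c_{j,0}[u]=y$&&$\g{Ans}_j[u]=y$\\
\bottomrule
\end{tabular}
\end{center}
In R6, $p^*=2^{j-1}\lfloor a/2^{j-1}\rfloor+n_c-1$. After expanding the premises at $u-1$, there are $O(H^2)$ rules. Each has a circuit that can be computed in time $\poly(s)$.

\begin{lemma}\label{lem:facts}
The derivable facts are exactly the intended facts.
\end{lemma}

\begin{proof}
\emph{Every derivable fact is intended.} It suffices to show that a rule with intended premises has an intended conclusion. This is clear for R1. For every other rule, let $t$ be the time of its first premise.
\begin{itemize}
\item In R2, we have $u-1=t=\pi_H(t)$. So $z=z_t$ and $y=y_t$, and Lemma~\ref{lem:records} applies. In R3, we have $u=t=\pi_H(t)$ and $\operatorname{addr}(u,z)=a_t$.
\item In R4 and R5, we have $u=\pi_j(t)$. By (P3), R4 applies only if $t$ is the first member of its $j$-group. In R5, the second premise belongs to the preceding member. Both rules therefore produce $n_j(t)$.
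\item In R6, both premises belong to time $t$, and $c=c_j(t)$. By~\eqref{eq:dest}, $p^*=\pi_{j-1}(t)$.
\item In R7, the index $u$ agrees with $\pi_{j,\ell}(t)$ outside position $\ell$, and with $p=\pi_{j-1}(t)$ in position $\ell$. So $u=\pi_{j,\ell+1}(t)$.
\item In R8 and R11, we have $u=\pi_{j,j}(t)=\pi_{j-1}(t)$. The second premise of R11 thus belongs to time $t$, and $y=y_t$.
\item In R9 and R10, we have $u=a_t$. In R9, the second premise forces $u<T$ and $z=z_u=y_t$. In R10, we have $y_t=z_\bot$.
\item In R12, we have $u=\pi_{j,\ell}(t)$, and the condition gives $u\upd\ell e=\pi_{j,\ell+1}(t)$. By Lemma~\ref{lem:route}, the second premise belongs to time $t$, so $y=y_t$. In R13, we have $u=\pi_{j,0}(t)=\pi_j(t)$.
\end{itemize}

\emph{Every intended fact is derivable.} We use induction on $t$. Assume that all intended facts of earlier times are derivable. Then R1 or R2 gives $\g{Rec}[t]$, and R3 gives $\g{Req}_H[t]$.

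Next take $j=H,\dots,1$ in turn, with $c=c_j(t)$. Rule R4 or R5 gives $\g{Cnt}_j[\pi_j(t)]$; by (P3), the second premise of R5 belongs to an earlier time. Rule R6 gives $\g{Fwd}^c_{j,0}[\pi_j(t)]$. Rule R7 with $e=\bit_\ell(\pi_j(t))$ gives $\g{Fwd}^c_{j,\ell+1}[\pi_{j,\ell+1}(t)]$ for $\ell=0,\dots,j-1$. Rule R8 then gives $\g{Req}_{j-1}[\pi_{j-1}(t)]$.

We have now derived $\g{Req}_0[a_t]$. If $a_t\ge T$, then R10 gives $\g{Ans}_0[a_t]$. Otherwise $a_t<t$, so $\g{Rec}[a_t]$ is derivable and R9 applies. Finally, take $j=1,\dots,H$ in turn. Apply R11, then R12 for $\ell=j-1,\dots,0$, and then R13. This gives the remaining facts of time $t$.
\end{proof}

By Lemma~\ref{lem:facts}, the program is consistent and derives $\g{Rec}[T-1]=z_{T-1}$. This record begins with $q_T$. Taking $X=\g{Rec}$ and $u=T-1$ proves Theorem~\ref{thm:array}.

\section{From Array Programs to Relation Programs}\label{sec:rel}

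\begin{definition}[Relation program~\cite{BM26}]
A \emph{relation program} $\Pi$ over $H$ bits has $|\Pi|$ variables, which denote subsets of $\bits^H$. Each variable $A$ has one equation $A:=E$, where $E$ is one of
\[
\top,\qquad\bot,\qquad[\bit_i=c],\qquad A_1\vee A_2,\qquad A_1\wedge A_2,\qquad A_1\upd ic .
\]
These expressions denote, in order, all strings, no strings, the strings whose bit $i$ is $c$, the union, the intersection, and the set of $u$ with $u\upd ic\in A_1$. We write $\sem A$ for the value of $A$ in the least solution. This solution is reached by starting from empty sets and applying the equations in rounds.
\end{definition}

We use nested expressions freely, with an auxiliary variable for each subexpression. In particular, $A\langle\mu\rangle$ applies the last operator once for each position of the mask $\mu$.

\begin{theorem}\label{thm:rel}
From a consistent array program of size $S$ and address length $H$, one can compute in time $\poly(S)$ a relation program over $H$ bits with the following property. For every array $X$, position $i$ and bit $c$, it has a variable $X^{i,c}$ with
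\[
\sem{X^{i,c}}=\{u:\text{some fact $X[u]=v$ with $\bit_i(v)=c$ is derivable}\}.
\]
\end{theorem}

\begin{proof}
We represent each wire by two sets, one for each truth value. We may assume that the circuits use only negation and binary conjunction. For a rule with premises $Y_m[u\langle\mu_m\rangle]$, introduce the variable
\[
D:=\bigwedge_{m=1}^n\big(Y_m^{0,0}\vee Y_m^{0,1}\big)\langle\mu_m\rangle ,
\]
which is $\top$ if $n=0$. For every wire $g$ of the circuit of this rule, introduce variables $G_g^0$ and $G_g^1$ as follows.
\begin{itemize}
\item If $g$ is bit $i$ of the index, put $G_g^c:=D\wedge[\bit_i=c]$.
\item If $g$ is bit $i$ of the $m$th premise, put $G_g^c:=D\wedge Y_m^{i,c}\langle\mu_m\rangle$.
\item If $g=\neg g'$, put $G_g^c:=D\wedge G_{g'}^{1-c}$.
\item If $g=g'\wedge g''$, put $G_g^1:=G_{g'}^1\wedge G_{g''}^1$ and $G_g^0:=G_{g'}^0\vee G_{g''}^0$.
\end{itemize}
Finally, let $X^{i,c}$ be the disjunction of $G^1_{\g{ok}}\wedge G^c_{\g{out}_i}$ over all rules whose conclusion is in $X$. Here $\g{out}_i$ is the wire for bit $i$ of the output value.

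Assign to $X^{i,c}$ the set in the statement. Assign to $D$ the set of $u$ for which every premise of its rule has a derivable value. These values are unique, by consistency. Assign to $G_g^c$ the set of those $u$ in $D$ for which $g$ evaluates to $c$ on these values. This assignment satisfies every equation, so it contains the least solution. This proves one inclusion.

For the other inclusion, we show by induction on derivations that a derivable fact $X[u]=v$ satisfies $u\in\sem{X^{i,\bit_i(v)}}$ for all $i$. Consider the last rule applied. By the induction hypothesis, $u\in\sem D$, and $u\in\sem{G_g^c}$ for every input wire $g$ with value $c$. The equations for the gates extend this to all wires, including $\g{ok}$ and $\g{out}_i$.
\end{proof}

\section{From Relation Programs to Intersection Non-Emptiness}\label{sec:aut}

Apart from determinism and the binary alphabets, the theorem of this section is due to Balasubramanian and Majumdar~\cite[Section~5]{BM26}. The encoding and the procedures below, including the gadget for conjunction, are theirs. We include a proof to keep the paper self-contained.

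\begin{theorem}\label{thm:aut}
Fix $k\ge1$. Given a relation program $\Pi$ over $H$ bits, a variable $A$ and a string $u$, one can compute a PDA $M_1$ and NFAs $M_2,\dots,M_k$ that accept a common word if and only if $u\in\sem A$. All of them are deterministic, and the input and stack alphabets are binary. Their sizes and the time to compute them are at most $(|\Pi|+H)^{O(1)}\,2^{H/2k+O(\sqrt H)}$.
\end{theorem}

\subsection{Part 1: The Encoding}

By adding unused bits, assume that $H=2k\beta$. We write a string as $xy$, where each of $x$ and $y$ consists of $k$ \emph{blocks} of $\beta$ bits. Put $\alpha=\lceil\sqrt\beta\,\rceil$. For a block $q$ with digits $q_0,\dots,q_{\alpha-1}$ in base $2^\alpha$, define, following Behrend~\cite{Behrend46},
\[
\varphi(q)=\sum_{i<\alpha}q_i\,2^{(\alpha+1)i}+2^{(\alpha+1)\alpha}\sum_{i<\alpha}q_i^2 .
\]
Since $\sum_iq_i^2<2^{3\alpha}$, we have $\varphi(q)<2^{L-2}$ for $L=\alpha^2+4\alpha+2=H/2k+O(\sqrt H)$. The digits of $q$ can be read off from $\varphi(q)$. So $\varphi$ is injective, and it can be computed and inverted in polynomial time. We apply $\varphi$ to $x$ and $y$ block by block.

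\begin{lemma}\label{lem:behrend}
If $\varphi(q)+\varphi(q')=2\varphi(q'')$, then $q=q'=q''$.
\end{lemma}

\begin{proof}
No carries occur in the lowest $\alpha$ digits in base $2^{\alpha+1}$. Hence $q_i+q'_i=2q''_i$ for all $i$, and $\sum_i(q_i^2+q_i'^2)=2\sum_iq_i''^2$. Together these give $\sum_i(q_i-q'_i)^2=0$.
\end{proof}

\subsection{Part 2: The Procedures}

We describe a nondeterministic recursive program with a binary stack and $k$ registers $r=(r_1,\dots,r_k)$ of $L$ bits each. A \emph{procedure} is a graph of locations with an entry and an exit. An edge carries a call of a procedure, a stack operation, or one of the following commands on a single register $r_j$:
\begin{itemize}
\item test or set a bit of $r_j$;
\item if $r_j=\varphi(q)$, test or set a bit of $q$, keeping the block encoded;
\item if $r_j=2\varphi(q)$, replace it by $\varphi(q)$.
\end{itemize}
Each command is a partial function on $\bits^L$, and an execution is blocked where the function is undefined. To \emph{guess} a bit of an encoded block means to choose between setting it to $0$ and setting it to $1$.

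Each variable $A$ has a procedure $P_A$, which depends on its equation.
\begin{itemize}
\item For $\top$, guess all bits of all blocks. For $\bot$, there is no path to the exit.
\item For $[\bit_i=c]$, guess all bits of all blocks. Test that the block bit corresponding to position $i$ is $c$. Do this before guessing if $i$ lies in $x$, and afterwards if $i$ lies in $y$.
\item For $A_1\vee A_2$, call either $P_{A_1}$ or $P_{A_2}$.
\item For $A_1\upd ic$ with $i$ in $x$, set that block bit to $c$ and call $P_{A_1}$. With $i$ in $y$, call $P_{A_1}$, test that the block bit is $c$, and then guess it.
\item For $A_1\wedge A_2$, perform the following eight stages. Arithmetic is done register by register, and blocks if a result lies outside $[0,2^L)$.
\end{itemize}
\begin{center}\small
\begin{tabular}{@{}llll@{}}
\toprule
&Action&Registers afterwards&Added to the stack\\
\midrule
1&push the registers twice&$r$&$r,\ r$\\
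2&call $P_{A_1}$&$r'$&$r,\ r$\\
3&pop one copy of $r$ and add it&$f:=r+r'$&$r$\\
4&guess $g$, subtract it, push $f+g$ and $g$&$f-g$&$r,\ (f+g,g)$\\
5&call $P_{A_2}$&$r''$&$r,\ (f+g,g)$\\
6&pop, check that $g=r''$, store $f+g$&$r+r'+r''$&$r$\\
7&pop $r$ and subtract it&$r'+r''$&nothing\\
8&replace each $2\varphi(q)$ by $\varphi(q)$&$(r'+r'')/2$&nothing\\
\bottomrule
\end{tabular}
\end{center}

Each stage needs $O(kL)$ locations, as it works one bit at a time. Stage~1 pushes the most significant bits first. Stages~3 and~7 therefore receive the least significant bits first, and keep the carry or borrow in the location. Stage~4 starts from the least significant bit and keeps both a carry and a borrow. In each position, it guesses the bit of $g$, overwrites the bit of $f$ with that of $f-g$, and pushes the bit of $f+g$ followed by the bit of $g$. Stage~6 pops these pairs. It compares the bit of $g$ with the register bit, and then overwrites the register bit with the bit of $f+g$.

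\begin{lemma}\label{lem:proc}
$P_A$ has a terminating execution from the register contents $r$ to the register contents $\hat r$ if and only if $r=\varphi(x)$ and $\hat r=\varphi(y)$ for some $xy\in\sem A$.
\end{lemma}

\begin{proof}
For ``only if'' we use induction on the length of the execution. For ``if'' we use induction on the round in which $xy$ enters $\sem A$. All cases other than conjunction follow directly from the definitions, because commands on blocks apply only to encoded blocks.

Let $A:=A_1\wedge A_2$, and consider a terminating execution. The induction hypothesis for the two calls gives
\[
r=\varphi(x),\quad r'=\varphi(y),\quad xy\in\sem{A_1},\qquad f-g=\varphi(x'),\quad r''=\varphi(y'),\quad x'y'\in\sem{A_2}.
\]
Stage~8 and Lemma~\ref{lem:behrend} force $y'=y$ and $\hat r=\varphi(y)$. By Stage~6, $g=r''=r'$. So $f-g=r$, and hence $x'=x$. Thus $xy\in\sem A$.

Conversely, let $xy$ lie in both $\sem{A_1}$ and $\sem{A_2}$. Let both calls lead from $\varphi(x)$ to $\varphi(y)$, and guess $g=\varphi(y)$. All intermediate values lie in $[0,3\cdot2^{L-2})$, so the execution terminates, and it ends with $\varphi(y)$.
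\end{proof}

\subsection{Part 3: The Automata}

Give the call edges distinct non-empty binary labels of equal length. Replace each call edge by two paths. The first goes from its source to the entry of the called procedure and pushes the label. The second goes from the exit of that procedure to the target of the edge and pops the label.

A procedure pops only bits that it has pushed itself, and it has popped all of them when it reaches its exit. So at an exit, the top of the stack is the label of the pending call, and the stack is empty if no call is pending. Hence the runs from the entry to the exit of $P_A$ that start and end with an empty stack are exactly its terminating executions.

The resulting graph has $n=\poly(|\Pi|+H)$ locations and edges. We use its edges as input letters.
\begin{itemize}
\item A state of $M_1$ is a location together with a value of $r_1$. On an edge that leaves the current location, $M_1$ moves to the target of that edge. It performs the stack operation or the command on $r_1$, if the edge has one.
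\item For $j\ge2$, a state of $M_j$ is a value of $r_j$. On an edge with a command on $r_j$, the automaton $M_j$ applies this command. On every other edge it stays where it is.
\end{itemize}
There is no transition where a command is undefined. For $u=xy$, the initial states are given by the entry of $P_A$ and $\varphi(x)$, and the final states by its exit and $\varphi(y)$. The automata are deterministic. They accept a common word exactly when that word lists the edges of a run from $\varphi(x)$ to $\varphi(y)$. By Lemma~\ref{lem:proc}, such a word exists if and only if $u\in\sem A$.

Finally, encode the letters by binary words of equal length. Replace the transitions that leave each state by a binary trie with fresh non-final inner states, and perform the stack operation on the last bit. This preserves determinism and the answer. Each automaton now has size $O(n^22^L)$. Its transitions can be listed by running through all states, at a cost of $\poly(|\Pi|+H)$ per state. This proves Theorem~\ref{thm:aut}.

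\section{Putting It All Together}\label{sec:fin}

We apply Theorems~\ref{thm:array}, \ref{thm:rel} and~\ref{thm:aut} in this order, and ask whether the first bit of $\g{Rec}[T-1]$ is $1$. Since $H=h+O(\log s)$, we obtain the following.

\begin{theorem}\label{thm:sim}
For every $k\ge1$ there is a constant $c_0$ with the following property. Given $M,x,W,h$ and $s$ as in Theorem~\ref{thm:array}, one can compute an instance $I(M,x,W,h)$ of the intersection non-emptiness problem whose automata are deterministic and have binary alphabets. Its size and the time to compute it are at most
\[
s^{c_0}\,2^{h/2k+c_0\sqrt h}.
\]
If $M$ with word size $W$ halts on $x$ within $2^h$ steps, then the instance is positive if and only if $M$ accepts $x$.
\end{theorem}

We now prove Theorem~\ref{thm:main}. Fix an integer $c_1\ge2k(c_0\sqrt{2k}+1)$ and let $c=c_1+1$. For given $N$ and $w$, put
\[
n=\lfloor\log N\rfloor,\qquad h=2kn-c_1\lceil\sqrt n\,\rceil,\qquad W=w+3n .
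\]
Below, the constants in $\log^{O(1)}N$ depend only on $\mathcal S$, $k$ and $\kappa$.

\paragraph*{The diagonal program.}
Let $D$ be a basic program that does the following on an input $x=(M,N,w)$, where $M$ is the text of a basic program and $N,w$ are written in binary.
\begin{enumerate}
\item Compute $I(M,x,W,h)$, and add isolated states until its size is $N$. Call the result $I$.
\item Simulate $\mathcal S$ with word size $w$ on the encoding of $I$.
\item Accept if $\mathcal S$ rejects, and reject if $\mathcal S$ accepts.
\end{enumerate}
The text of $D$ depends only on $\mathcal S$ and $k$. We run $D$ with word size $W$ on the input $x=(D,N,w)$.

\paragraph*{The running time.}
For this input, $s=\log^{O(1)}N$. By the choice of $c_1$,
\[
\frac h{2k}+c_0\sqrt h\ \le\ n-\frac{c_1}{2k}\sqrt n+c_0\sqrt{2kn}\ \le\ n-\sqrt n .
\]
So for large $N$, the bound in Theorem~\ref{thm:sim} is at most $N$. Step~1 is therefore well defined, and it takes time $N\log^{O(1)}N$, including the encoding of $I$.

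In Step~2, $D$ keeps the $2^w$ cells of $\mathcal S$ in an unused part of its own $2^W$ cells. It simulates one instruction of $\mathcal S$ in $\poly(w)=\log^{O(1)}N$ steps. Suppose that $\mathcal S$ halts on $I$ within $N^{2k}/2^{c\sqrt{\log N}}$ steps. Then $D$ halts within
\[
\Big(N+N^{2k}\,2^{-(c_1+1)\sqrt{\log N}}\Big)\log^{O(1)}N
\]
steps. For large $N$ this is at most $2^h$, because $2^h=\Omega\big(N^{2k}\,2^{-c_1\sqrt{\log N}}\big)$.

By Theorem~\ref{thm:sim}, the instance $I$ is then positive if and only if $D$ accepts $x$. By Step~3, this happens if and only if $\mathcal S$ rejects $I$. So the answer of $\mathcal S$ on $I$ is wrong. This proves Theorem~\ref{thm:main}. Note that Step~1 constructs the hard instance explicitly.

\paragraph*{Two-way pushdown automata.}
A two-way pushdown automaton with $m$ heads has a finite control, a stack with a bottom marker, and $m$ read-only heads that move in both directions on an input between endmarkers. We use Cook's theorem~\cite{Cook71}: \emph{every language in $\mathrm{2DPDA}(m)$ is decidable in time $O(n^m)$ on a RAM with $O(\log n)$-bit words.} His algorithm considers the $O(n^m)$ combinations of a state, head positions and a top stack symbol. It memoizes the state and head positions at which that symbol is popped, and so it works for any number of heads.

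Theorem~\ref{thm:twoway} is thus a consequence of the following statement. The link between the two problems is known~\cite{CMS22,BCM25}, and we give the direction that we need.

\begin{theorem}
For every $k\ge1$ there is a language $L_k\in\mathrm{2NPDA}(k)$ that no deterministic word RAM with $O(\log n)$-bit words decides in time $O(n^{2k-\epsilon})$, for any $\epsilon>0$.
\end{theorem}

\begin{proof}
Encode an instance with binary alphabets as $k$ lists, one for each automaton. An entry consists of a source state, a label and a target state. States are written in binary with a common length, and a label is a single tape symbol. There is one entry for each transition. There is also an entry labeled $\g{start}$ whose target is the initial state, and for each final state an entry labeled $\g{stop}$ with that state as its source. After padding, the encoding has a length $n=O(N\log N)$ that depends only on $N$.

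We define a two-way automaton whose $i$th head stays in the $i$th list, beginning at the $\g{start}$ entry. To \emph{advance} a head, the automaton pushes the target of the current entry and moves the head to a nondeterministically chosen entry of the same list. It then reads the source of that entry from right to left while popping, and blocks on a mismatch. The rest of the stack is not affected, and it is used to hold the stack of $M_1$.

In each round, the automaton advances all $k$ heads. If all of them reach transitions on the same letter, it performs the stack operation of the first transition and starts a new round. If all of them reach $\g{stop}$ entries and the stack of $M_1$ is empty, it accepts. Otherwise it blocks. Let $L_k$ be its language.

The encoding of an instance lies in $L_k$ if and only if the instance is positive. An algorithm for $L_k$ with running time $O(n^{2k-\epsilon})$ would solve these instances in time $O((N\log N)^{2k-\epsilon})$. This contradicts Theorem~\ref{thm:main} for this encoding.
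\end{proof}

\begin{remark}\label{rem:sat}
The barrier noted in~\cite{BM26} for $k=1$ applies to RAMs and to every $k$. The product of the $k$ automata is a PDA of size $O(N^k)$. So positive instances have certificates that can be checked in time $N^{2k+o(1)}$~\cite{CMS22}, and the problem reduces to SAT instances of size $N^{2k+o(1)}$~\cite{GS89,Cook88}. A lower bound of $N^{2k+\epsilon}$ would therefore show that SAT has no algorithm with running time $n^{1+o(1)}$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:sim} also bears on upper bounds for Turing machines. Suppose that a multitape machine solves pushdown reachability in time $O(N^{4-\epsilon})$, where $0<\epsilon<1$. Then $T$ steps of a RAM with $O(\log T)$-bit words, on an input $x$, can be simulated on tapes in time $\poly(|x|)\,T^{2-\epsilon/2+o(1)}$. For large $T$, this would beat the quadratic simulation of~\cite{CR73}. The classical multitape bound for $\mathrm{2NPDA}(1)$ is $O(n^4)$~\cite{AHU68}.
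\end{remark}

\section{Conclusion}

The exponent $2k$ of Balasubramanian and Majumdar holds for all deterministic word RAM algorithms, and this separates deterministic from nondeterministic two-way pushdown automata. The proof uses the fact that a least fixed point does not prescribe an order of evaluation. This lets a fixed system of equations follow the data-dependent memory accesses of a RAM, with addresses barely longer than $\log T$.

Two questions remain. Our diagonalization does not apply to randomized algorithms, and we do not know a super-linear lower bound for them. Also, the loss of $2^{O(\sqrt{\log N})}$ comes entirely from the Behrend encoding in Section~\ref{sec:aut}, since the simulation of the RAM loses only polylogarithmic factors. It would be interesting to know whether this loss can be avoided.

\subsection*{AI Methodology}

The proofs and the text of this paper were produced by an AI model. They have not been checked with a proof assistant.

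\end{document}
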